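\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem*{problem}{Scroll Problem}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\reg}{{\rm reg}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}

\title{Singular Scrolls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove, in any characteristic, that a normal $n$-dimensional scroll over an $m$-dimensional base is a projective bundle if its singular locus has dimension at most $n-2m$. This follows from a sharp bound, valid for all $n$ and $m$, on the codimension in which a scroll can degenerate.
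\end{abstract}

\maketitle

\section{Introduction}

We address the following question from adjunction theory.

\begin{problem}
Let $\varphi:X\to Y$ be a scroll with normal total space. How singular must $X$ be if $\varphi$ is not a projective bundle? In which codimension on $Y$ can the fibres degenerate?
\end{problem}

A scroll has linear projective spaces as general fibres, and its canonical class is relatively that of a projective bundle. Its special fibres may have larger dimension. For a smooth complex $X$, Beltrametti and Sommese conjectured that no degeneration occurs when $\dim X\ge 2\dim Y-1$ (\cite[14.1.10]{BS}, see also \cite[5.3]{AW} and \cite[1.5]{HN}). We solve the problem for arbitrary normal singularities, over an algebraically closed field of any characteristic. The bound involves only the dimension of the singular locus. We put $\dim\emptyset=-1$; the other conventions are in Section 2.

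\begin{mainthm}
Let $\varphi:X\to Y$ be a projective surjective morphism of normal varieties, with $\dim X=n$, $\dim Y=m$ and $d=n-m\ge1$. Let $L$ be a $\varphi$-ample Cartier divisor such that
\begin{itemize}
\item[(a)] $(X,L)$ is a linear $\PP^d$-bundle over a dense open subset of $Y$,
\item[(b)] $K_X+(d+1)L$ is $\mathbb Q$-Cartier and numerically trivial over $Y$.
\end{itemize}
Let $s$ be the largest dimension of a fibre of $\Sing X\to Y$.

Then, outside a closed subset of $Y$ of codimension at least $d+1-s$, the variety $Y$ is smooth and $(X,L)$ is a linear $\PP^d$-bundle over it.

In particular, if $\dim\Sing X\le n-2m$, then $X$ and $Y$ are smooth and $X=\PP(\varphi_*\OO_X(L))$.
\end{mainthm}

For example, a scroll with $n\ge 2m$ cannot have a finite nonempty singular locus. If $X$ is a complex manifold and $\varphi$ has connected fibres, then (a) follows from (b) by \cite{KO}. So the case $s=-1$ contains the conjecture of Beltrametti and Sommese.

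The bound is attained for every $s$ with $-1\le s\le d-1$, and for larger $s$ there is nothing to prove. Indeed, let $2\le r\le d+2$ and $m\ge r$, and consider
$$
X=\{y_1v_1+\dots+y_rv_r=0\}\subset \mathbb A^m\times\PP^{d+1},\qquad Y=\mathbb A^m,\qquad L=\OO(1).
$$
Then $X$ is normal and $K_X\sim-(d+1)L$. The fibres jump in codimension $r$. The singular locus is $\{y_i=v_i=0,\ i\le r\}$, so $s=d+1-r$. For $m=r$ we get $\dim\Sing X=n-2m+1$. Thus the bound cannot be improved even for hypersurface singularities of multiplicity two. The smooth case $r=d+2$ is the standard example, cf.\ \cite{BW}.

Most of the proof uses neither the base $Y$ nor (b). It also gives the following extension of a theorem of Ein \cite[1.7]{Ein}, who treated very ample divisors on complex manifolds.

\begin{corollary}
Let $L$ be an ample Cartier divisor on a normal projective $n$-fold $X$. Assume that $X_\reg$ contains a subvariety $P\simeq\PP^d$ with trivial normal bundle and $\OO_P(L)\simeq\OO(1)$, where $n/2\le d<n$ and $\dim\Sing X\le 2d-n$.

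1) There is a small resolution $\mu:X'\to X$, isomorphic over $X_\reg$, such that $(X',\mu^*L)$ is a linear $\PP^d$-bundle over a smooth projective variety, with $P$ as a fibre.

2) If $X$ is $\mathbb Q$-factorial, then $\mu$ is an isomorphism.
\end{corollary}

The proof rests on the comparison between the discrepancy of a valuation and the codimension of its center. The limits of the general fibres form a projective bundle which maps birationally onto $X$. Let $F$ be a component of the fundamental locus of this map, not contained in $\Sing X$. In Section 3 we show that the exceptional divisor of the blow-up of $F$ is itself a family of such limits. Its discrepancy is so small that the differential of the map has constant rank. In Section 4 we prove a triviality criterion for vector bundles on projective space. In Section 5 we apply it to the normal bundle of $F$, restricted to a linear subspace which avoids $\Sing X$. This produces a free line in $F$, which is impossible. No global generation of $L$, vanishing theorem or resolution of singularities is used.

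The earlier work concerns complex manifolds. Fujita \cite[2.12]{Fuj} showed that equidimensional scrolls are projective bundles. Wi\'sniewski \cite[2.6]{Wi2} proved the conjecture of Beltrametti and Sommese for $L$ very ample and $n\ge2m$, and there are results for bases of small dimension in \cite{So}, \cite{BSW} and \cite{Ti}. The projective bundle of limits is due, in characteristic zero, to H\"oring and Novelli \cite{HN} and to Araujo and Druel \cite{AD}. The Appendix constructs it in any characteristic. Recognizing a blow-up from its Jacobian is a classical idea, cf.\ \cite[1.1]{ESB}. The Chern class computation in Section 4 is the one which Tango \cite{Ta} used for morphisms from projective spaces to Grassmannians.

\section{Background}

We work over an algebraically closed field $k$. A \emph{variety} is an integral quasi-projective $k$-scheme, and $X_\reg$ is the smooth locus of $X$.

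\subsection*{2.1. Projective bundles}
We write $\PP(E)={\rm Proj}\,\Sym E$. A \emph{linear $\PP^d$-bundle} is a pair $(\PP(E),\OO(1))$ with $E$ locally free of rank $d+1$.

If $N$ is a vector bundle of rank $c$, then $\PP(N^*)$ is the bundle of lines in $N$, with tautological subbundle $\OO(-1)$. Let $q$ be its projection and $\xi=c_1(\OO(1))$. The Segre classes $\sigma_j(N)=q_*(\xi^{c-1+j})$ satisfy $c(N)\cdot\sum_j\sigma_j(N)=1$ \cite[3.1, 3.2]{Ful}.

\subsection*{2.2. Birational morphisms}
Let $\mu:X'\to X$ be a projective birational morphism of normal varieties. Its \emph{fundamental locus} $\Sigma\subset X$ is the set of points with positive dimensional fibre. It is closed, of codimension at least two. By Zariski's Main Theorem the fibres are connected, and $\mu$ is an isomorphism over $X\setminus\Sigma$. Over any $\mathbb Q$-factorial open subset of $X$, in particular over $X_\reg$, the set $\mu^{-1}(\Sigma)$ has pure codimension one \cite[1.40]{De}.

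We also use that a dominant unramified morphism from a variety to a normal variety is \'etale \cite[I.9.11]{SGA}.

\subsection*{2.3. Discrepancies}
Let $v$ be a divisorial valuation, with value group $\mathbb Z$, which has a center on a smooth variety $X$. Its \emph{discrepancy} $a(v,X)$ is the order along $v$ of the Jacobian determinant of a birational morphism to $X$ on whose source $v$ is a divisor.

If a square matrix of functions has corank $b$ at a point, then its determinant has multiplicity at least $b$ there. Hence
$$
a(v,X)\ge c-1 \quad\text{if the center of $v$ has codimension $c$.}
$$
Equality holds for the valuation $\ord_F$ obtained by blowing up the generic point of a subvariety $F$ of codimension $c$.

A nontrivial restriction of a divisorial valuation to an intermediate field $k\subset K\subset k(X)$ is a multiple of a divisorial valuation. This follows from Zariski's criterion in terms of the transcendence degree of the residue field \cite[2.45]{KM}.

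\subsection*{2.4. Rational curves}
The following facts hold in any characteristic.

(R1) Let $f:\PP^1\to X_\reg$ be a morphism. The dimension of $\Hom(\PP^1,X)$ at $f$ is at least $\deg f^*T_X+\dim X$. The tangent space at $f$ to the scheme of morphisms with $0\mapsto f(0)$ is $H^0(\PP^1,f^*T_X(-1))$ \cite[II.1.7]{Ko}.

(R2) Let $X$ be projective, $M$ a nef divisor, and $C\subset X_\reg$ a complete curve with $K_X\cdot C<0$ and $M\cdot C=0$. Then every point of $C$ lies on a rational curve of $M$-degree zero \cite[II.5.8]{Ko}.

(R3) Let $X$ be projective and $f:\PP^1\to X$ nonconstant. Assume that $f$ moves in a family of dimension at least two with $f(0)$ and $f(\infty)$ fixed. Then $f_*\PP^1$ is numerically equivalent to a connected cycle of rational curves through $f(0)$ which is reducible or nonreduced \cite[3.2]{De}.

\subsection*{2.5. The bundle of limits}
The theorem and its corollary have a common setting.

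\smallskip
$(*)$ \emph{$X$ is a normal variety of dimension $n=d+m$ with $d\ge1$, the morphism $\varphi:X\to Y$ is projective, and $L$ is a $\varphi$-ample Cartier divisor. A dense open subset $U\subset X$, polarized by $L$, is a linear $\PP^d$-bundle over a smooth variety $S$, and $\varphi$ contracts its fibres.}
\smallskip

Here $m=\dim S$, while $Y$ may have smaller dimension. The number $s$ is defined as in the Main Theorem. The following is proved in the Appendix.

\begin{proposition}\label{limits}
Assume $(*)$. There are a normal variety $T$, projective over $Y$ and containing $S$ as a dense open subset, a bundle $\pi:X'=\PP(E)\to T$ with fibres $P_t\simeq\PP^d$, and a projective birational $Y$-morphism $\mu:X'\to X$, such that

i) $\mu^*\OO_X(L)=\OO_{X'}(1)$, and $\mu$ identifies $\pi^{-1}(S)$ with $U$ over $S$,

ii) a given subvariety of $X$ equals $\mu(P_t)$ for at most finitely many $t\in T$.
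\end{proposition}

By i), $\mu$ is finite on each $P_t$, and $\mu^{-1}(U)=\pi^{-1}(S)$. By ii),
\begin{equation}\label{sweep}
\dim\mu(\pi^{-1}(C))=d+1\quad\text{for every curve } C\subset T.
\end{equation}
From now on $\Sigma$ denotes the fundamental locus of this morphism $\mu$.

\section{Blowing up the fundamental locus}

In this section we assume $(*)$, and $F$ is an irreducible component of $\Sigma$ which is not contained in $\Sing X$. Let $c=\codim_XF\ge2$.

\begin{lemma}\label{gauss}
There is a birational morphism $T_1\to T$ from a smooth affine variety, and a function $\tau$ on $T_1$ whose divisor $D$ is smooth and irreducible, with the following properties. Let $X_1=X'\times_TT_1$, let $\mu_1:X_1\to X$ be the induced morphism, and let $G\subset X_1$ be the preimage of $D$. Then

i) $\ord_G=\ord_F$, so that $\mu_1(G)$ is dense in $F$,

ii) on $\mu_1^{-1}(X_\reg)$, the divisor of the Jacobian determinant of $\mu_1$ is $(c-1)G$.
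\end{lemma}

\begin{proof}
Let $v=\ord_F$. Its center on $X'$ lies over the generic point of $F$, which belongs to $X_\reg$. By 2.2 this center lies on a prime divisor contained in $\mu^{-1}(\Sigma)$. That divisor misses $\pi^{-1}(S)$, so it has the form $\pi^{-1}(D')$ for a prime divisor $D'\subset T\setminus S$.

Hence $v|_{k(T)}$ is nontrivial, with center in $D'$. By 2.3 it is a multiple of $\ord_D$, for a prime divisor $D$ on a normal variety $T_1$ with a birational morphism to $T$. Shrink $T_1$ around the generic point of $D$. We may then assume that $T_1$ is smooth and affine, that $D={\rm div}(\tau)$ is smooth, and that $T_1\setminus D\to S$ is an open immersion. So $\mu_1$ is an open immersion outside $G$.

Since $D$ maps into $D'$, we have $\mu_1(G)\subset\Sigma$. Since $X_1\to T_1$ is proper, $v$ has a center on $X_1$. This center lies in $G$ and dominates $F$. Thus $F\subset\overline{\mu_1(G)}\subset\Sigma$. As $F$ is a component of $\Sigma$, we get $\overline{\mu_1(G)}=F$.

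On $\mu_1^{-1}(X_\reg)$ the Jacobian divisor is $aG$, and $a\ge c-1$ by 2.3. The chain rule gives
$$
c-1=a(v,X_\reg)=a(v,X_1)+a\,v(\tau),
$$
where $v(\tau)\ge1$ and $a(v,X_1)\ge0$. Therefore $a=c-1$ and $a(v,X_1)=0$. By 2.3 the center of $v$ on $X_1$ is a divisor, so $v=\ord_G$.
\end{proof}

Let $\nu:\tilde F\to F\subset X$ be the normalization, and let $h:G\to\tilde F$ be the lift of $\mu_1|_G$. Put
$$
G^\circ=G\cap\mu_1^{-1}(X_\reg),\qquad Z=h(G^\circ).
$$
Note that $h^{-1}(Z)=G^\circ$. Lemma \ref{gauss} identifies $G$ with the exceptional divisor over $F$ only birationally. We need this identification at every point of $G^\circ$, including those which map to singular points of $F$.

\begin{proposition}\label{open}
1) $Z$ is a smooth open subset of $\tilde F$, the morphism $h:G^\circ\to Z$ is smooth, and $\nu:Z\to X_\reg$ is unramified. In particular $N=\nu^*T_X/T_Z$ is a vector bundle of rank $c$ on $Z$.

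2) There is an open immersion $j:G^\circ\to\PP(N^*)$ over $Z$ such that $j^*\OO(-1)$ is trivial.
\end{proposition}

\begin{proof}
1) Let $p\in G^\circ$ be a closed point. The Jacobian determinant of $\mu_1$ has multiplicity exactly $c-1$ at $p$. So $d\mu_1$ has rank at least $n-c+1$ at $p$, and its restriction to the hyperplane $T_pG$ has rank at least $n-c$.

Choose a smooth locally closed subvariety $M\subset G^\circ$ through $p$, of dimension $n-c$, on which $\mu_1$ is unramified. Then $h|_M:M\to\tilde F$ is unramified. It is dominant because $\dim\tilde F=n-c$, hence \'etale by 2.2. Therefore $\tilde F$ is smooth at $h(p)$, the morphism $h$ is smooth at $p$, and $\nu$ is unramified at $h(p)$.

2) By 1), $d\mu_1$ maps $T_pG$ onto $T_{h(p)}Z$, which has dimension $n-c$. The rank of $d\mu_1$ is larger, so $d\mu_1$ embeds the normal bundle of $G^\circ$ in $X_1$ as a subbundle of $h^*N$. This normal bundle is trivial, since $G={\rm div}(\tau)$. The subbundle defines a morphism $j$ with $j^*\OO(-1)$ trivial.

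We check that $j$ is \'etale at $p$. Take formal coordinates $x_1,\dots,x_{n-c},y_1,\dots,y_c$ on $X$ at $\mu_1(p)$, such that the formal germ of $Z$ at $h(p)$ is given by $y_1=\dots=y_c=0$. On $X_1$ we can write $y_i=\tau u_i$, and $j$ is given by $[u_1:\dots:u_c]$. We may assume that $u_1$ is a unit. With $dx=dx_1\wedge\dots\wedge dx_{n-c}$ we have
$$
dx\wedge dy_1\wedge\dots\wedge dy_c
=y_1^{c-1}\,dx\wedge dy_1\wedge d(u_2/u_1)\wedge\dots\wedge d(u_c/u_1).
$$
By Lemma \ref{gauss}, the left side is $\tau^{c-1}$ times a generator of the canonical sheaf of $X_1$. So the functions $x_i$, $y_1$ and $u_i/u_1$ $(i\ge2)$ are formal coordinates on $X_1$ at $p$. As $G$ is defined by $y_1$, the functions $x_i$ and $u_i/u_1$ are coordinates on $G$. They are the pull-backs by $j$ of coordinates on $\PP(N^*)$. Thus $j$ is \'etale.

Over the generic point of $F$, the same formula shows that $j$ is the map from $G$ to the exceptional divisor of the blow-up of $F$. This map is birational, because $\ord_G=\ord_F$. An \'etale birational morphism of smooth varieties is an open immersion.
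\end{proof}

\section{Vector bundles on projective space}

The section of $\PP(N^*)$ given by a trivial subbundle of $N$ can often be contracted. We show that if it is contracted by a proper map to a space of small dimension, with fibres finite over the base, then $N$ is trivial on lines.

\begin{proposition}\label{trivial}
Let $N$ be a vector bundle of rank $c\ge2$ on $\Lambda=\PP^e$, and let $q:Q=\PP(N^*)\to\Lambda$ be the projection. Let $Q^\circ\subset Q$ be an open subset such that

i) $\OO_Q(1)$ is trivial on $Q^\circ$,

ii) $Q^\circ$ contains a section $\Lambda_0$ of $q$,

iii) there is a proper morphism $\rho:Q^\circ\to A$ to an affine variety of dimension at most $e$, whose fibres are finite over $\Lambda$.

Then $e\ge c-1$, and $N$ is trivial on every line of $\Lambda$.
\end{proposition}

By i), the section $\Lambda_0$ corresponds to a trivial line subbundle $\OO_\Lambda\subset N$. Put $\xi=c_1(\OO_Q(1))$.

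\begin{lemma}\label{nef}
Under the hypotheses of Proposition \ref{trivial}, $\xi$ is nef.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{trivial}]
The base and the fibres of $\rho$ have dimension at most $e$, while $\dim Q^\circ=e+c-1$. So $c-1\le e$.

Step 1. We show that $\xi^{e+1}\cdot H_1\cdots H_{c-2}=0$ for all nef classes $H_i$ on $Q$.

We may assume that $\rho$ is surjective. Let $\bar A$ be a projective closure of $A$, with an effective ample Cartier divisor $A_\infty$ whose support is $\bar A\setminus A$. Let $\tilde Q$ be the normalization of the closure of the graph of $\rho$ in $Q\times\bar A$, with projection $\tilde\rho:\tilde Q\to\bar A$. Since $\rho$ is proper, $\tilde\rho^{-1}(A)=Q^\circ$.

By i), the pull-back of $\xi$ to $\tilde Q$ is represented by a divisor supported in $\tilde\rho^{-1}(\bar A\setminus A)$. Hence $B-\xi$ is effective for $B=b\,\tilde\rho^*A_\infty$ and $b\gg0$. Both $B$ and $\xi$ are nef, the latter by Lemma \ref{nef}. Replacing the factors $\xi$ by $B$ one at a time, we obtain
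$$
0\le\xi^{e+1}\cdot H_1\cdots H_{c-2}\le B^{e+1}\cdot H_1\cdots H_{c-2}=0 .
$$
The last equality holds because $\dim\bar A\le e$.

Step 2. Let $\lambda$ be the hyperplane class, so that the Chow ring of $\Lambda$ is $\mathbb Z[\lambda]/(\lambda^{e+1})$. By Step 1,
$$
\sigma_j(N)\cdot\lambda^{e-j}=\xi^{c-1+j}\cdot q^*\lambda^{e-j}=0\qquad\text{for } e-c+2\le j\le e.
$$
So the total Segre class of $N$ is a polynomial in $\lambda$ of degree at most $e-c+1$. The total Chern class is a polynomial of degree at most $c-1$, since $N$ has a trivial line subbundle. Their product has degree at most $e$, and it equals $1$ modulo $\lambda^{e+1}$. It therefore equals $1$ in $\mathbb Z[\lambda]$, and both polynomials are constant. In particular $c_1(N)=0$.

On a line, $N^*$ is nef and has degree zero. Hence it is trivial.
\end{proof}

\begin{proof}[Proof of Lemma \ref{nef}]
Assume that $\xi$ is negative on a curve in $Q$, and let $C$ be the normalization of this curve. Since $\xi$ is $q$-ample, $C\to\Lambda$ is finite. The pull-back $N_C$ of $N$ contains two line subbundles: $\OO_C$, and the pull-back $M$ of $\OO_Q(-1)$, which has positive degree. Let $N'\subset N_C$ be the subbundle of rank two which they span generically. The map $M\to N'/\OO_C$ is nonzero, so $\deg(N'/\OO_C)>0$.

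The ruled surface $R=\PP(N'^*)$ is finite over $Q$. The subbundle $\OO_C$ gives a section $C_0\subset R$, with normal bundle $N'/\OO_C$, which maps into $\Lambda_0$. Let $R^\circ\subset R$ be the preimage of $Q^\circ$. It is an open neighborhood of $C_0$, and it is proper over $A$.

Every regular function on $R^\circ$ is constant. Indeed, after subtracting a constant we may assume that the function vanishes on $C_0$. If it vanished there to a finite order $i\ge1$, it would give a nonzero section of $\OO_{C_0}(-iC_0)$, which has negative degree.

Since $A$ is affine, $R^\circ\to A$ is constant. So $R^\circ$ is complete, that is $R^\circ=R$. The image of $R$ then lies in one fibre of $\rho$, and it contains a line in a fibre of $q$. This contradicts iii).
\end{proof}

\section{Proof of the Main Theorem}

\begin{lemma}\label{lines}
Assume $(*)$. Let $\ell$ be a line in a fibre of $\pi$, such that $\mu(\ell)$ lies in $X_\reg$ and meets $\Sigma$. Then $\mu^*T_X|_\ell$ is not globally generated.
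\end{lemma}

\begin{proof}
The lines in fibres of $\pi$ which map into $X_\reg$ form an irreducible family. It contains the lines of $U$, so $\deg\mu^*T_X|_\ell=d+1$. Parametrize $\ell$ so that the induced morphism $f:\PP^1\to X$ satisfies $x=f(0)\in\Sigma$. If $f^*T_X$ is globally generated, then $h^0(f^*T_X(-1))=d+1$. By (R1), the scheme $\Hom(\PP^1,X;0\mapsto x)$ then has dimension at most $d+1$ at $f$.

The fibre $\mu^{-1}(x)$ is connected and has positive dimension. So it contains an irreducible curve $\Gamma$ through the point $0$ of $\ell$. The image $\pi(\Gamma)$ is a curve, since $\mu$ is finite on the fibres of $\pi$. The linear embeddings of $\PP^1$ into fibres of $\pi$ which send $0$ into $\Gamma$ form an irreducible variety. Composing them with $\mu$, we get an irreducible constructible set
$$
\mathcal H\subset\Hom(\PP^1,X;0\mapsto x),\qquad f\in\mathcal H.
$$
The image of $\mathcal H$ under evaluation at $\infty$ is dense in $\mu(\pi^{-1}(\pi(\Gamma)))$, which has dimension $d+1$ by \eqref{sweep}. The nonempty fibres of this evaluation have positive dimension, because they are stable under the automorphisms of $\PP^1$ fixing $0$ and $\infty$. Hence $\dim\mathcal H\ge d+2$, a contradiction.
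\end{proof}

\begin{lemma}\label{key}
Assume $(*)$. If $F$ is an irreducible component of $\Sigma$ which is not contained in $\Sing X$, then
$$
m-\dim\varphi(F)\ge d+1-s.
$$
\end{lemma}

\begin{proof}
Put $r=m-\dim\varphi(F)$ and assume that $r\le d-s$. We use the notation of Section 3. The affine variety $D$ has dimension $m-1$ and dominates $\varphi(F)$. So $r\ge1$, and the fibre $D_y$ over a general point $y\in\varphi(F)$ has dimension $r-1$.

Let $P\simeq\PP^d$ be the fibre of $G\to D$ over a closed point of $D_y$. The morphism $\mu_1$ is finite on $P$ and maps it into $\varphi^{-1}(y)$. Hence $\dim(P\setminus G^\circ)\le s$. Since $r-1\le d-s-1$, there is a linear subspace
$$
\Lambda\subset P\cap G^\circ,\qquad\dim\Lambda=r-1.
$$
Put $N_\Lambda=(h^*N)|_\Lambda$ and
$$
Q=\PP(N_\Lambda^*)=\Lambda\times_Z\PP(N^*),\qquad Q^\circ=\Lambda\times_ZG^\circ .
$$
We verify the hypotheses of Proposition \ref{trivial} with $e=r-1$.

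By Proposition \ref{open}, $Q^\circ$ is open in $Q$ and $\OO_Q(1)$ is trivial on it. The inclusion $\Lambda\subset G^\circ$ gives a section of $Q^\circ\to\Lambda$. Since $h(\Lambda)\subset Z$ and $h^{-1}(Z)=G^\circ$, we have
$$
Q^\circ=\Lambda\times_{\tilde F}G .
$$
This is closed in $\Lambda\times G$, so the projection $\rho:Q^\circ\to G\to D$ is proper. Its fibres are finite over $\Lambda$, because $h$ is finite on each fibre of $G\to D$. Finally, $\mu_1(\Lambda)$ lies over $y$. So the image $A$ of $\rho$ is a closed subvariety of $D_y$, which makes it affine of dimension at most $r-1$.

Therefore $\Lambda$ contains a line $\ell$, and $h^*N$ is trivial on it. The bundle $T_G|_\ell$ is an extension of a trivial bundle by $T_P|_\ell$, so it is globally generated. So is its quotient $h^*T_Z|_\ell$. The exact sequence
$$
0\to h^*T_Z|_\ell\to\mu_1^*T_X|_\ell\to h^*N|_\ell\to0
$$
shows that $\mu_1^*T_X|_\ell$ is globally generated. But the image of $\ell$ in $X'$ is a line in a fibre of $\pi$, and $\mu_1(\ell)\subset F\cap X_\reg$. This contradicts Lemma \ref{lines}.
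\end{proof}

\begin{lemma}\label{small}
Assume $(*)$, $\Sigma\subset\Sing X$ and $s\le d-1$. Then

1) $T$ is smooth, and $\mu$ is an isomorphism in codimension one.

2) If $g:\PP^1\to T$ is a nonconstant morphism into a fibre of $T\to Y$, then $\deg g^*E\ge d-s$.
\end{lemma}

\begin{proof}
1) The set $\mu^{-1}(\Sing X)$ meets every $P_t$ in dimension at most $s<d$, and it misses the general $P_t$. So it has codimension at least two in $X'$. Its complement is isomorphic to $X_\reg$, hence smooth, and it meets every $P_t$. Since $\pi$ is a projective bundle, $T$ is smooth.

2) As $L$ is $\varphi$-ample, $\OO(1)$ is nef on $\PP(g^*E)$. So $g^*E=\OO^{\oplus i}\oplus E^+$ with $E^+$ ample or zero. Assume $i\ge1$ and consider $\PP^1\times\PP^{i-1}\subset\PP(g^*E)$. The curves $\PP^1\times\{w\}$ map nontrivially to $X'$. They have $L$-degree zero and lie over one point $y\in Y$, so $\mu$ contracts them. Hence the image of $\PP^{i-1}$ in $X$, which has dimension $i-1$, lies in $\Sigma\cap\varphi^{-1}(y)$. Thus $i\le s+1$, and this also holds if $i=0$. We get $\deg g^*E\ge d+1-i\ge d-s$.
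\end{proof}

The next lemma is a form of the inequality of Ionescu \cite{Io} and Wi\'sniewski \cite{Wi1}. We recall the proof, since we need it in any characteristic.

\begin{lemma}\label{length}
Let $\psi:T\to Y$ be a projective birational morphism, with $T$ smooth and with fibres of dimension at most $e$. If $\psi$ contracts a curve $C$ with $K_T\cdot C<0$, then it contracts a rational curve $\Gamma$ with $-K_T\cdot\Gamma\le e$.
\end{lemma}

\begin{proof}
Extend $\psi$ to a morphism of projective varieties $\bar T\to\bar Y$. Then $T$ is the preimage of $Y$. Let $M$ be the pull-back of an ample divisor on $\bar Y$. By (R2), $\psi$ contracts a rational curve. Choose such a curve $\Gamma$ of least degree with respect to an ample divisor on $\bar T$. Let $g:\PP^1\to\Gamma$ be a normalization with $g(0)\ne g(\infty)$.

By (R1), $g$ lies on a component $\mathcal H$ of $\Hom(\PP^1,T)$ of dimension at least $-K_T\cdot\Gamma+\dim T$. The members of $\mathcal H$ are nonconstant and have $M$-degree zero, so their images are contracted by $\psi$. Hence the image of the evaluation at $0$ and $\infty$ has dimension at most $\dim T-1+e$. Its general fibre has dimension at most one, by (R3) and the minimality of $\Gamma$. So $\dim\mathcal H\le\dim T+e$.
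\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $S\subset Y$ be the largest smooth open subset over which $(X,L)$ is a linear $\PP^d$-bundle. By (a) it is dense. So $(*)$ holds, and the morphism $\psi:T\to Y$ is birational. Assume that $Y\setminus S$ has an irreducible component $V$ of codimension $r\le d-s$. In particular $s\le d-1$.

Shrinking $Y$ around the generic point of $V$ does not increase $s$. So we may assume that $Y\setminus S=V$, and that every component of $\Sigma$ dominates $V$. Since $\dim\psi^{-1}(V)\le m-1$, we may also assume that all fibres of $\psi$ have dimension at most $r-1$.

Every component $F$ of $\Sigma$ now satisfies $m-\dim\varphi(F)=r\le d-s$. By Lemma \ref{key}, $\Sigma\subset\Sing X$. By Lemma \ref{small}, $T$ is smooth and $K_{X'}=\mu^*K_X$. Hence
$$
\pi^*(K_T+\det E)\sim K_{X'}+(d+1)\mu^*L=\mu^*(K_X+(d+1)L),
$$
and $K_T+\det E$ is numerically trivial over $Y$, by (b).

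Suppose that $\psi$ contracts a curve $C$. Then $\mu(\pi^{-1}(C))$ lies in a fibre of $\varphi$, and it has dimension $d+1$ by \eqref{sweep}. So
$$
-K_T\cdot C=\deg E|_C=(\mu^*L)^{d+1}\cdot\pi^{-1}(C)>0.
$$
Lemma \ref{length} gives a contracted rational curve $\Gamma$ with $-K_T\cdot\Gamma\le r-1$. On the other hand, Lemma \ref{small} gives
$$
-K_T\cdot\Gamma=\deg E|_\Gamma\ge d-s\ge r.
$$
Therefore $\psi$ contracts no curve. Since $Y$ is normal, $\psi$ is an isomorphism. Then $\mu$ is a morphism over $T=Y$ which is finite on each fibre, so it is an isomorphism as well. Thus $Y$ is smooth and $(X,L)$ is a linear $\PP^d$-bundle over it. This contradicts $V\ne\emptyset$, and proves the first assertion.

If $\dim\Sing X\le n-2m=d-m$, then $d+1-s\ge m+1$. So $S=Y$.
\end{proof}

\begin{proof}[Proof of the Corollary]
Put $m=n-d$. The normal bundle of $P$ is trivial, so $\Hilb(X)$ is smooth of dimension $m$ at $[P]$, and the universal family is \'etale over $X$ along $P$. Choose a smooth irreducible neighborhood $S$ of $[P]$ over which the universal family $\mathcal U$ is a linear $\PP^d$-bundle, \'etale over $X_\reg$. We claim that two distinct members $P_1$, $P_2$ are disjoint.

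Suppose first that $P_1\cap P_2$ contains a curve $C$. The preimage of $P_1$ in $\mathcal U$ is \'etale over $P_1\simeq\PP^d$. Let $M$ be its connected component which contains the copy of $C$ in the fibre over $[P_2]$. Take a function on $S$, regular and zero at $[P_2]$, and let $u$ be its pull-back to $M$. If $u\ne0$, let $i\ge1$ be its multiplicity at a general point of $C$. The terms of order $i$ of $u$ form a nonzero section of
$$
\Sym^i\Omega_M|_C=\Sym^i\Omega_{\PP^d}|_C .
$$
By the Euler sequence this bundle embeds into a sum of copies of $\OO_C(-i)$, so it has no sections. Hence $u=0$, and $M$ maps to the point $[P_2]$. Then $\dim(P_1\cap P_2)=d$, which is absurd.

So $P_1\cap P_2$ is finite. If $2d>n$, it is empty, because its components have dimension at least $2d-n$. If $2d=n$, it is empty because $P_1\cdot P_2=P_1^2=c_d(N_{P_1/X})=0$. This proves the claim.

It follows that $\mathcal U\to X$ is an open immersion. So $(*)$ holds with $Y$ a point and $s=\dim\Sing X\le d-m$. Lemma \ref{key} gives $\Sigma\subset\Sing X$, and Lemma \ref{small} gives 1). If $X$ is $\mathbb Q$-factorial, then $\Sigma=\emptyset$ by 2.2, which is 2).
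\end{proof}

\begin{remark}
The morphism $\mu$ in the Corollary need not be an isomorphism. Let $T$ be the blow-up of a point of $\PP^m$, where $2\le m\le d$. Let $A$ be the pull-back of $\OO(1)$ and let $H$ be very ample. On $\PP(A\oplus H^{\oplus d})$, the bundle $\OO(1)$ is globally generated. It contracts only the copy of the exceptional divisor in the section $\PP(A)$. The resulting variety $X$ has one singular point and satisfies the hypotheses.
\end{remark}

\section{Appendix}

We prove Proposition \ref{limits}. In characteristic zero such models are constructed in \cite{HN} and \cite{AD}. We start with a well known characterization of projective space, cf.\ \cite{KO}.

\begin{lemma}\label{degreeone}
Let $L$ be an ample line bundle on a projective variety $Z$ of dimension $d$, with $L^d=1$. Then $h^0(L)\le d+1$. If equality holds, then $(Z,L)\simeq(\PP^d,\OO(1))$.
\end{lemma}

\begin{proof}
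We use induction on $d$, the case $d=0$ being clear. Let $\tilde Z$ be the normalization, and let $D\subset\tilde Z$ be the divisor of a nonzero section of $L$. It has degree one and no embedded points, so it is integral. Hence
$$
h^0(Z,L)\le h^0(\tilde Z,L)\le1+h^0(D,L)\le d+1.
$$
If equality holds, then $H^0(Z,L)=H^0(\tilde Z,L)$ surjects onto $H^0(D,L)$, and $(D,L)\simeq(\PP^{d-1},\OO(1))$. So $L$ is globally generated. It defines a finite morphism $Z\to\PP^d$ of degree one, which is an isomorphism.
\end{proof}

\begin{proof}[Proof of Proposition \ref{limits}]
Embed $X\subset\PP^N\times Y$ so that $\OO(1)$ is a multiple $aL$, up to a pull-back from $Y$. Put $\delta=a^d$. The family $U\to S$ defines an injective morphism $S\to\Hilb(X/Y)$. Let $H$ be the normalization in $k(S)$ of the closure of its image. It is projective over $Y$, and carries a flat family whose total space is irreducible. Every member has pure dimension $d$ and $L$-degree one. So its support is irreducible and has multiplicity one.

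Chow forms define a morphism from $H$ to the product of a projective space with $Y$ \cite[5.4]{Mu}. Two closed points have the same image exactly when the corresponding members have the same support. Let $H\to T$ be the Stein factorization of this morphism. Then $T$ is normal and projective over $Y$. The map $S\to T$ is injective and birational, hence an open immersion.

Let $\mathcal Z\subset X\times_YT$ be the image of the family, with its reduced structure. Its reduced fibre $Z_t$ over a closed point is a variety of dimension $d$ and $L$-degree one, and each variety occurs for only finitely many $t$. Let $X'$ be the normalization of $\mathcal Z$, with projections $\pi:X'\to T$ and $\mu:X'\to X$. It remains to show that $(X',\mu^*L)$ is a linear $\PP^d$-bundle over $T$.

Step 1. Every closed fibre of $\pi$ is irreducible, and $\pi$ is smooth at its general point.

Fix $t$. After shrinking $T$ around $t$, a general linear projection gives a finite surjective morphism $\mathcal Z\to\PP^d\times T$ of degree $\delta$. Since $Z_t$ has degree $\delta$ in $\PP^N$, some point of $\PP^d\times\{t\}$ has $\delta$ distinct preimages. Let $R$ be the henselization of the local ring at this point. It is a normal domain. Over $R$, the algebra of $\mathcal Z$ is torsion-free of rank $\delta$, and it is a product of $\delta$ local rings. Each factor has rank one, so it equals $R$. Thus $\mathcal Z\to T$ is smooth along a dense open subset of $Z_t$, and $X'=\mathcal Z$ there. Every component of $\pi^{-1}(t)$ has dimension at least $d$ and is finite over $Z_t$, so it dominates $Z_t$. This proves Step 1.

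Step 2. Let $T_0\subset T$ be the open set over which $\pi$ is flat with geometrically reduced fibres. It contains every point of codimension one. Indeed, $\pi$ is flat over such a point. The fibre there has no embedded points because $X'$ is normal, and it is generically smooth by Step 1.

A closed fibre over $T_0$ is integral and has degree one, and $h^0(\mu^*L)\ge d+1$ on it by semicontinuity. By Lemma \ref{degreeone} it is $(\PP^d,\OO(1))$. So $(X',\mu^*L)$ is a linear $\PP^d$-bundle over $T_0$.

Step 3. Put $E=\pi_*\mu^*\OO_X(L)$. This sheaf is reflexive, since $X'$ is normal and $\pi$ is equidimensional. Fix a closed point $t\in T$. By Step 1, over an \'etale neighborhood of $t$ there is a section of $\pi$ along which $\pi$ is smooth. Taking first order jets in the fibre directions along this section gives a map $E\to J$, where $J$ is locally free of rank $d+1$. It is an isomorphism over $T_0$, hence everywhere.

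So $E$ is locally free, and a local basis of $E$ restricts to $d+1$ linearly independent sections on the reduced fibre over $t$. By Lemma \ref{degreeone} they have no common zero. We obtain a morphism $X'\to\PP(E)$ which pulls $\OO(1)$ back to $\mu^*\OO_X(L)$. It is finite and birational, and $\PP(E)$ is normal. Hence it is an isomorphism.
\end{proof}

\end{document}
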